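\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}

\begin{document}

\title{Zeta functions at zero in higher Teichm\"uller theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed oriented surface of Euler characteristic $\chi<0$. We show that the Ruelle zeta function of every Hitchin, maximal or $\Theta$-positive representation of $\Gamma$ has a pole of order exactly $|\chi|$ at $s=0$. For every Hitchin representation we also show that the Poincar\'e series $\sum_\gamma\|\rho(\gamma)\|^{-s}$ takes the value $1/\chi$ there. These results extend theorems of Dyatlov--Zworski and Dang--Rivi\`ere to higher rank, and address questions of Guedes Bonthonneau, Lefeuvre and Weich.
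\end{abstract}

\maketitle

\section{Introduction}

One of the main reasons for continuing a zeta function to the whole plane is that its behaviour at special points can carry topological information. For a closed hyperbolic surface, the order of the Ruelle zeta function at the origin determines the genus. In this article we show that the same is true throughout higher Teichm\"uller theory.

Let $S$ be a closed oriented surface of Euler characteristic $\chi<0$, let $\Gamma=\pi_1(S)$, and let $\mathcal P$ be the set of primitive conjugacy classes in $\Gamma\setminus\{1\}$. To a projective Anosov representation $\rho:\Gamma\to\mathrm{SL}(d,\R)$ we attach
\[
\zeta(s,\rho)=\prod_{[\gamma]\in\mathcal P}\big(1-e^{-s\ell_\rho(\gamma)}\big)^{-1}
\quad\text{and}\quad
\eta(s,\rho)=\sum_{\gamma\in\Gamma}\|\rho(\gamma)\|^{-s}.
\]
Here $\ell_\rho(\gamma)$ is the logarithm of the spectral radius of $\rho(\gamma)$, and $\|\cdot\|$ is the Euclidean operator norm. Pollicott and Sharp \cite{PS} introduced $\zeta(s,\rho)$ and extended it meromorphically to $\C$. Guedes Bonthonneau, Lefeuvre and Weich \cite{GLW} extended the Poincar\'e series. They asked whether the order of $\zeta$ and the value of $\eta$ at zero are topological, and suggested that the second question might be approachable for Hitchin representations near the Fuchsian locus.

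We answer both questions on the whole Hitchin component.

\begin{thm}\label{intro}
Let $\rho:\Gamma\to\mathrm{SL}(d,\R)$ be any Hitchin representation. Then $\zeta(s,\rho)$ has a pole of order exactly $|\chi|$ at $s=0$. Moreover $\eta(s,\rho)$ is holomorphic at $s=0$, and $\eta(0,\rho)=1/\chi$.
\end{thm}

Theorems \ref{main} and \ref{poincare} give fuller statements. The first covers all $\Theta$-positive representations, all positive combinations of the corresponding fundamental weights, and all unitary $L$-functions. Theorem \ref{sharp} shows that the order can jump if a coefficient is negative.

The geometric input is that the limit curve has finite length. This confines the contributions at $s=0$ to forms of degree $0$ and $1$, however large $d$ may be. The order of the pole then depends on whether a cup product in the cohomology of $\Gamma$ is non-degenerate. We prove that it is by expressing the obstruction as a sum of variances of martingales, all with the same sign.

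The paper is arranged as follows. Section \ref{sec:rep} reviews earlier work and states the results. Section \ref{sec:curve} studies the action of $\Gamma$ on the limit curve. In section \ref{sec:transfer} we use transfer operators to relate the order at zero to cohomology, which we compute in section \ref{sec:pole}. Section \ref{sec:poincare} treats the Poincar\'e series, and the last section treats weights of mixed sign.

\section{Representations and zeta functions}\label{sec:rep}

\subsection{Negatively curved surfaces}
For a hyperbolic surface the order of the Ruelle zeta function at zero follows from the Selberg trace formula (see \cite{Fried}). In variable curvature one has the following two results.

\begin{thm}[Dyatlov and Zworski \cite{DZ}]
For a smooth negatively curved metric on $S$, the product $\prod(1-e^{-s\,\mathrm{length}})^{-1}$ over primitive closed geodesics has a pole of order $|\chi|$ at $s=0$.
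\end{thm}

\begin{thm}[Dang and Rivi\`ere \cite{DR}]
For such a metric, the sum $\sum e^{-s\,\mathrm{length}}$ over the geodesic arcs joining two distinct points has the value $1/\chi$ at $s=0$.
\end{thm}

Twisted versions of the first theorem are in \cite{CP} and \cite{HT}. These arguments concern smooth flows in dimension three. The natural three-dimensional flow of a Hitchin representation has low regularity. Delarue, Monclair and Sanders \cite{DMS} realise it as the basic set of an analytic contact flow in dimension $2d-1$. However, already for contact Anosov flows in dimension five, the order at zero can change under small perturbations \cite{CDDP}.

\subsection{Anosov representations}
Fix a hyperbolic structure on $S$ whose fundamental domain is a regular polygon $P\subset\mathbb H^2$, with all vertices in the orbit of a point $o$. Write $|\gamma|=\dist(o,\gamma o)$ and identify $\partial\Gamma$ with $\partial\mathbb H^2$. Let $V$ be a Euclidean vector space. We represent elements of $\mathrm{PGL}(V)$ by matrices of determinant $\pm1$, with singular values $\sigma_1\ge\sigma_2\ge\cdots$.

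\begin{definition}
A representation $\rho:\Gamma\to\mathrm{PGL}(V)$ is \emph{projective Anosov} if there are $a,C>0$ with
\[
\delta(\gamma):=\sigma_2(\rho(\gamma))/\sigma_1(\rho(\gamma))\le Ce^{-a|\gamma|}\qquad(\gamma\in\Gamma).
\]
\end{definition}

We use the following standard facts \cite{Lab,GW,BPS}. There are continuous equivariant maps $\xi$ and $\theta$ from $\partial\Gamma$ to the lines and to the hyperplanes of $V$, and $\xi(x)\subset\theta(z)$ if and only if $x=z$. If $\gamma^+$ is the attracting fixed point of $\gamma\neq1$, then $\xi(\gamma^+)$ is the attracting line of $\rho(\gamma)$. Let $u(\gamma)$ be the image of the line most expanded by $\rho(\gamma)$. Then $u(\gamma)\to\xi(x)$ as $\gamma o\to x$. The hyperplane orthogonal to the most expanded line tends to $\theta(z)$ as $\gamma^{-1}o\to z$.

\begin{definition}
Let $V'$ be the span of the lines $\xi(x)$, and let $V''=V'\cap\bigcap_z\theta(z)$. The \emph{core} of $\rho$ is the induced representation on $V'/V''$. We call $\rho$ \emph{rectifiable} if the image of the curve $\xi$ in $\mathbb P(V'/V'')$ has finite length. This holds in particular when $\xi$ has finite length.
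\end{definition}

\begin{example}[Hitchin representations]\label{ex:hitchin}
A Hitchin representation is a deformation of the composition of a Fuchsian representation with the irreducible representation $\mathrm{SL}(2,\R)\to\mathrm{SL}(d,\R)$. It is irreducible, and all the ratios $\sigma_{i+1}/\sigma_i$ decay exponentially \cite{Lab}. For $d\ge3$ and $0<j<d$ the representation $\wedge^j\rho$ is $(1,1,2)$-hyperconvex \cite[\S9]{PSW1}. The limit curve of a $(1,1,2)$-hyperconvex representation is $C^1$, and its tangents are the limits of the planes spanned by the two longest axes of the image of the unit ball \cite[\S7]{PSW1}. So all these representations are rectifiable.
\end{example}

Let $G$ be a connected semisimple real algebraic group with Cartan projection $\kappa$. For each simple restricted root $\alpha$ there is an irreducible proximal representation $\tau_\alpha$ whose highest weight $\varpi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$. For a suitable Euclidean norm, $\log\|\tau_\alpha(g)\|=\varpi_\alpha(\kappa(g))$ \cite[Chapter 6]{BQ}. For $\mathrm{SL}(d,\R)$ these are the exterior powers.

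\begin{example}[Positive representations]\label{ex:positive}
The $\Theta$-positive representations $\rho:\Gamma\to G$ include the Hitchin representations into split groups and the maximal representations into Hermitian groups of tube type. For $\alpha\in\Theta$, the representation $\tau_\alpha\circ\rho$ is projective Anosov and has positive cross ratio \cite[Theorem A]{BGLPW}. Regarding hyperplanes as linear forms, this says that
\[
x\mapsto\big|\langle\theta(z),\xi(x)\rangle/\langle\theta(z'),\xi(x)\rangle\big|
\]
is monotone on each arc of $\partial\Gamma\setminus\{z,z'\}$. Such ratios give local affine coordinates for the core, so $\tau_\alpha\circ\rho$ is rectifiable.
\end{example}

\subsection{Zeta functions and Poincar\'e series at zero}
Let $\ell$ be a linear combination of functions $\ell_\rho$, and let $U$ be a finite-dimensional unitary representation of $\Gamma$. We use the same letter for its space. Where the product converges, put
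\[
\zeta(s,\ell,U)=\prod_{[\gamma]\in\mathcal P}\det\big(1-e^{-s\ell(\gamma)}U(\gamma)\big)^{-1}.
\]
Meromorphic extensions of such functions were obtained in \cite{PS,DMS,GLW}, and zero-free strips in \cite{PS,DMS,CS}.

\begin{thm}\label{main}
Let $\ell$ be a finite combination, with positive real coefficients, of functions $\ell_\rho$ for rectifiable projective Anosov representations $\rho$ of $\Gamma$. Then $\zeta(s,\ell,U)$ is meromorphic on $\C$ and has a pole of order exactly $|\chi|\dim U$ at $s=0$.
\end{thm}

In particular, the unmarked spectrum $\{\ell(\gamma):[\gamma]\in\mathcal P\}$, counted with multiplicity, determines the genus.

\begin{thm}\label{poincare}
Let $\rho:\Gamma\to G$ be either a Hitchin representation into $\mathrm{SL}(d,\R)$, with $\Theta$ the set of all simple roots, or a Zariski dense $\Theta$-positive representation. Let $\varphi\ne0$ be a combination of the $\varpi_\alpha$, $\alpha\in\Theta$, with non-negative coefficients, and let $a,b\in G$. Then
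\[
\eta(s)=\sum_{\gamma\in\Gamma}e^{-s\varphi(\kappa(a\rho(\gamma)b))}
\]
extends meromorphically to a half-plane $\mathrm{Re}(s)>-\epsilon$ with $\epsilon>0$. It is holomorphic at $0$, and $\eta(0)=1/\chi$.
\end{thm}

\begin{remark}
Omitting the identity from the sum gives $1/\chi-1$. The expected value is recorded in \cite{GLW} as $1-1/\chi$, which agrees with this up to sign. For $d=2$ our sign is that of \cite{DR}.
\end{remark}

The zeta function is defined for every linear form which is positive on the limit cone. In that generality its order at zero is not topological.

\begin{thm}\label{sharp}
There are Fuchsian representations $\rho_1,\rho_2:\Gamma\to\mathrm{PSL}(2,\R)$ and $t>0$ such that $\ell=\ell_{\rho_1}-t\ell_{\rho_2}\ge\frac12\ell_{\rho_1}$, and the pole of $\zeta(s,\ell,1)$ at $s=0$ has order greater than $|\chi|$.
\end{thm}

\section{Surface groups and limit curves}\label{sec:curve}

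\subsection{Action on projective space}
Let $\rho$ be projective Anosov. Write $O_R(\gamma)$ for the arc of $x\in\partial\Gamma$ such that the ray from $\gamma^{-1}o$ to $x$ passes within $R$ of $o$. The arc $O_1(\gamma)$ contains a half circle, as seen from $o$, and so it contains one of four fixed quarter circles.

\begin{lemma}\label{contract}
For each $R$ there are $\epsilon(R),C>0$ such that, if $x\in O_R(\gamma)$ and $y=[v]$ is within $\epsilon(R)$ of $\xi(x)$, then
\[
\|\rho(\gamma)v\|\ge C^{-1}\|\rho(\gamma)\|\,\|v\|,\quad \|D_y\gamma\|\le C\delta(\gamma),\quad \dist(\gamma y,u(\gamma))\le C\delta(\gamma).
\]
\end{lemma}

\begin{proof}
The singular value decomposition gives affine coordinates $w_i$ in the source and $w_i'$ in the target, for $i\geq 2$, in which $\gamma$ is the map
\begin{equation}\label{svd}
w_i'=(\sigma_i/\sigma_1)\,w_i .
\end{equation}
For $|\gamma|$ large the $w_i$ are uniformly bounded near $\xi(O_R(\gamma))$, since otherwise a limit would give $\xi(x)\subset\theta(z)$ with $x\ne z$. The three estimates follow.
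\end{proof}

\begin{lemma}\label{core}
The core $\rho^c$ is projective Anosov and strongly irreducible. There is a homomorphism $h_0:\Gamma\to\R$ with $\log\|\rho\|=\log\|\rho^c\|+h_0+O(1)$.
\end{lemma}

\begin{proof}
The lines $\xi(x)$ are uniformly transverse to $V''$. By Lemma \ref{contract}, the map induced by $\rho(\gamma)$ on $V'/V''$ has norm comparable to $\|\rho(\gamma)\|$. Its exterior square has norm $O(\|\wedge^2\rho(\gamma)\|)$. This gives the Anosov property, and $h_0$ comes from normalising the determinant. A non-zero subspace of the core is not contained in every $\theta(z)$. If it is invariant under a subgroup of finite index, it therefore contains some $\xi(\gamma^+)$, and hence every $\xi(x)$.
\end{proof}

Suppose now that $\rho$ is irreducible and rectifiable. Let $m$ be the length measure of $\xi$ on $\partial\Gamma$, and let $v_x\in\xi(x)$ be a unit vector. For almost every $x$ the tangent to the curve gives a unit bivector $\tau(x)\in\wedge^2V$, up to sign. The Jacobian of $\gamma$ with respect to $m$ is
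\begin{equation}\label{jac}
\|\wedge^2\rho(\gamma)\tau(x)\|/\|\rho(\gamma)v_x\|^2 .
\end{equation}
For $E\subset\partial\Gamma$ measurable, let $W_E$ be the smallest subspace containing $\tau(x)$ for almost all $x\in E$. Put $W=W_{\partial\Gamma}$. Estimates of the following kind go back to \cite{PoS,PSW2}.

\begin{lemma}\label{shadow}
The image under $\xi$ of any arc spans $V$. For $R\ge1$ we have $m(\gamma O_R(\gamma))\asymp\delta(\gamma)$. Moreover
\[
\|\wedge^2\rho(\gamma)|_W\|\asymp\|\wedge^2\rho(\gamma)\|
\quad\text{and}\quad
\sup_n\sum_{n\le|\gamma|<n+1}\delta(\gamma)<\infty .
\]
In particular, $\sum_\gamma\delta(\gamma)^2e^{\epsilon|\gamma|}<\infty$ for some $\epsilon>0$.
\end{lemma}

\begin{proof}
Some translate of a given arc contains any prescribed finite set, which proves the first assertion. Lemma \ref{contract} gives the upper bound for the length. Let $I\subset O_1(\gamma)$ be one of the quarter circles. The bivectors $v_x\wedge v_y$ with $x,y\in I$ span $\wedge^2V$, so one of them has an image of norm at least $\sigma_1\sigma_2/C$. Then $\xi(\gamma x)$ and $\xi(\gamma y)$ are at distance at least $\delta(\gamma)/C$, which is the lower bound. Comparing it with \eqref{jac} gives the assertion about $W$. Finally, the arcs $\gamma O_1(\gamma)$ with $n\le|\gamma|<n+1$ have bounded overlap.
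\end{proof}

\subsection{Ergodicity}
The measure $m$ need not be ergodic; see \cite{Yao} for a study of its ergodic components. We isolate a condition under which it is ergodic in a strong sense.

\begin{definition}
An irreducible rectifiable representation $\rho$ is \emph{simple} if there is a strongly irreducible $\rho':\Gamma\to\mathrm{GL}(n,\R)/\{\pm1\}$ with $\|\rho'(\gamma)\|\asymp\|\wedge^2\rho(\gamma)\|$.
\end{definition}

This property passes to subgroups of finite index. Its use below is modelled on the treatment of irreducible matrix products in \cite{FK}.

\begin{prop}\label{ergodic}
Let $\rho$ be simple, and let $\Gamma$ act by isometries on a Euclidean space. Then every measurable equivariant map $F$ from $(\partial\Gamma,m)$ to this space is almost everywhere constant.
\end{prop}

\begin{proof}
For almost every $x$, the averages of $\min(1,|F-F(x)|)$ over arcs containing $x$ tend to zero as the arcs shrink. Fix such an $x$. Choose $\gamma_no\to x$ at bounded distance from a ray, with $\gamma_n^{-1}o\to z$. By Lemma \ref{shadow} we may assume that
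\[
A_n=\wedge^2\rho(\gamma_n)|_W/\|\wedge^2\rho(\gamma_n)\|\longrightarrow A\ne0 .
\]
A compact arc $I\not\ni z$ lies in $O_R(\gamma_n)$ for large $R$ and $n$. The Jacobian \eqref{jac} is at least $\delta(\gamma_n)\|A_n\tau\|$. Averaging over $\gamma_nO_R(\gamma_n)$ therefore gives
\[
\int_I\min\big(1,|F-\gamma_n^{-1}F(x)|\big)\,\|A_n\tau\|\,\dd m\to0 .
\]
So $F$ is almost everywhere equal to the constant $\lim\gamma_n^{-1}F(x)$ on the set $\{A\tau\ne0\}$, which has positive measure.

First let $F=1_E$, where $E$ is invariant and neither $E$ nor $E^c$ is null. A point of $E$ gives $\gamma_n$ and $A$ with $AW_{E^c}=0$. A point of $E^c$ gives $\gamma_n'$ and $A'$ with $A'W_E=0$. Both subspaces are invariant and their sum is $W$, so $A'W\subset W_{E^c}$. Hence $A\circ\wedge^2\rho(g)\circ A'=0$ for every $g\in\Gamma$, and
\[
\|\rho'(\gamma_ng\gamma_n')\|=o\big(\|\rho'(\gamma_n)\|\,\|\rho'(\gamma'_n)\|\big).
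\]
Taking normalised limits we find $B,B'\neq0$ with $B\rho'(g)B'=0$ for all $g$. This contradicts irreducibility. Thus $\Gamma$ acts ergodically, and so does each subgroup of finite index.

For general $F$, the first paragraph and ergodicity show that $F$ takes values in a single orbit. The map $A$ kills all but exactly one of the spaces $W_{F^{-1}(y)}$, for $y$ in this orbit. These spaces are permuted transitively, so none lies in the sum of the others. Hence the orbit is finite. The stabiliser of $y$ acts ergodically, so $F^{-1}(y)$ has full measure.
\end{proof}

\subsection{Reduction to simple representations}

\begin{lemma}\label{reduce}
Let $\rho$ be irreducible and rectifiable. On a subgroup $\Gamma'$ of finite index we have $\log\|\rho\|=\sum_\alpha n_\alpha\log\|\rho_\alpha\|+O(1)$, for finitely many simple representations $\rho_\alpha$ of $\Gamma'$ and numbers $n_\alpha>0$.
\end{lemma}

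\begin{proof}
Let $G$ be the identity component of the Zariski closure of the matrices $\pm\rho(\gamma)$, and let $\Gamma'$ be the corresponding subgroup. The group $G$ acts irreducibly, is unimodular and contains a proximal element, so it is semisimple. Write the highest weight of $V$ as $\sum_{\alpha\in\Theta}n_\alpha\varpi_\alpha$ with $n_\alpha>0$, and put $\rho_\alpha=\tau_\alpha\circ\rho$. This gives the formula.

The ratio $\sigma_2/\sigma_1$ is comparable to $\max_{\alpha\in\Theta}e^{-\alpha\circ\kappa}$ for $\rho$, and to $e^{-\alpha\circ\kappa}$ for $\rho_\alpha$. So $\rho_\alpha$ is projective Anosov. The curve $\xi$ lies in the orbit $G/P_\Theta$ of the highest weight line. The limit curve of $\rho_\alpha$ is its image under a smooth map, and so has finite length. Finally, $2\varpi_\alpha-\alpha$ dominates every weight of $\wedge^2\tau_\alpha$. An irreducible summand containing this weight serves as $\rho'$.
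\end{proof}

For a representation $\rho_j$ put $c_j(\gamma,[v])=\log(\|\rho_j(\gamma)v\|/\|v\|)$.

\begin{lemma}\label{data}
Let $\ell$ be as in Theorem \ref{main}. There are a smooth action of $\Gamma$ on a product $X=\mathbb P(V_1)\times\dots\times\mathbb P(V_r)$, a smooth cocycle $c:\Gamma\times X\to\R$, and a normal subgroup $\Gamma'$ of finite index with the following properties.
\begin{enumerate}
\item $\Gamma'$ acts on the factors by simple representations $\rho_j$, and $\xi=(\xi_1,\dots,\xi_r):\partial\Gamma\to X$ is $\Gamma$-equivariant.
\item On $\Gamma'$ we have $c=\sum_jt_jc_j+h_0$, with $t_j>0$ and $h_0$ a homomorphism.
\item $c(\gamma,\xi(\gamma^+))=\ell(\gamma)$ for all $\gamma\neq1$.
\item There is $a>0$ such that, for each $R$ and suitable $\epsilon(R),C>0$, we have $\|D_y\gamma\|\le Ce^{-a|\gamma|}$ and $c(\gamma,y)\ge a|\gamma|-C$ whenever $y$ is within $\epsilon(R)$ of $\xi(O_R(\gamma))$.
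\end{enumerate}
\end{lemma}

\begin{proof}
Lemmas \ref{contract}, \ref{core} and \ref{reduce} give such data $X',\xi',c'$ for a normal subgroup $\Gamma'$ of finite index $n$. Let $g_1,\dots,g_n$ be coset representatives, and write $g_i\gamma=\gamma_ig_{\pi(i)}$ with $\gamma_i\in\Gamma'$. On $X=(X')^n$ put
\[
(\gamma y)_i=\gamma_iy_{\pi(i)},\qquad \xi(x)_i=\xi'(g_ix),\qquad c(\gamma,y)=\frac1n\sum_ic'(\gamma_i,y_{\pi(i)}).
\]
Properties (1), (2) and (4) are inherited. Property (3) holds on $\Gamma'$ since $\ell$ is a class function on $\Gamma$, and it follows on $\Gamma$ by taking powers.
\end{proof}

From now on $\Lambda=\xi(\partial\Gamma)\subset X$.

\section{Transfer operators and the order at zero}\label{sec:transfer}

This section does not use the signs of the $t_j$. Let $\Omega^k$ be the space of germs along $\Lambda$ of smooth complex $k$-forms on $X$. Then $c$ defines a class in $H^1(\Gamma,\Omega^0)$. For $\gamma\ne1$, let $\gamma_0$ be the primitive element of which it is a positive power, and let $D_\gamma$ be its derivative at $\xi(\gamma^+)$. For $\mathrm{Re}(s)$ large put
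\[
\mathcal D_k(s)=\sum_{[\gamma]\ne1}\ell(\gamma_0)\,e^{-s\ell(\gamma)}\tr U(\gamma^{-1})\,\frac{\tr\wedge^kD_\gamma}{\det(1-D_\gamma)}.
\]
As in \cite{Ruelle}, the alternating sum removes the denominators:
\begin{equation}\label{alt}
\sum_k(-1)^k\mathcal D_k(s)=-\frac{\zeta'}{\zeta}(s,\ell,U^*).
\end{equation}

\begin{prop}\label{order}
The function $\mathcal D_k$ is meromorphic on $\C$, with simple poles and integer residues. The spaces $H^i=H^i(\Gamma,\Omega^k\otimes U)$ have finite dimension, and $\sum(-1)^i\dim H^i=0$; the same holds for germs of sections of an invariant direct summand of $\wedge^kT^*X\otimes U$. If the complex
\begin{equation}\label{bock}
0\to H^0\xrightarrow{\ c\,\cup\ }H^1\xrightarrow{\ c\,\cup\ }H^2\to0
\end{equation}
is exact at $H^0$, then
\[
\operatorname{Res}_{s=0}\mathcal D_k\ge\dim H^1-2\dim H^0,
\]
with equality if and only if it is exact everywhere.
\end{prop}

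In rank one, the relation between divisors of zeta functions and group cohomology goes back to Patterson; see \cite{BO}. A Markov coding can miscount finitely many conjugacy classes, and each such class changes the order at zero. We therefore use transfer operators acting on chains. They push chains towards a boundary point, in the spirit of \cite{Min}.

\subsection{Transfer operators}
Let $\mathcal C$ be the space of smooth $U$-valued $k$-forms on $X$, and let $\NN$ be the subspace of those which vanish near $\Lambda$. Thus $\mathcal C/\NN=\Omega^k\otimes U$. For $s\in\C$ we have a right action
\[
f\cdot\gamma=e^{-sc(\gamma,\cdot)}U(\gamma)^{-1}\gamma^*f .
\]
Let $Y$ be an invariant geodesic triangulation of $\mathbb H^2$ with vertex set $\Gamma o$, which we identify with $\Gamma$. Choose representatives $\sigma_a$ for the orbits of simplices, the vertex representative being $1$. Then $\mathcal C\otimes_\Gamma C_*(Y)$ is a finite sum of copies of $\mathcal C$, and its boundary operator $\partial_s$ is entire in $s$. We also write $\NN$ for the chains with coefficients in $\NN$. Modulo $\NN$, the homology at $s=0$ is
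\[
H_i(\Gamma,\Omega^k\otimes U)\cong H^{2-i}(\Gamma,\Omega^k\otimes U),
\]
by Poincar\'e duality. The derivative $\partial_0'$ induces the cap product with $\pm c$ on homology, which corresponds to \eqref{bock}.

A \emph{kernel} is a family of linear maps $A(y)$ of $C_*(Y)$, for $y\in X$, with $A(\gamma y)\gamma=\gamma A(y)$. We require that the coefficient $A(\sigma,\tau)(y)$ of $\tau$ in $A(y)\sigma$ is smooth, and vanishes unless $\tau$ is within a bounded distance of $\sigma$. A kernel defines operators
\[
A_s(f\otimes\sigma)=\sum_\tau A(\sigma,\tau)f\otimes\tau ,
\]
compatibly with composition. Each component of $A_s$ is a finite sum of terms $f\mapsto(af)\cdot\gamma$. We call $\gamma$ a \emph{branch at $y$} if $\gamma y\in\operatorname{supp}a$.

Let $r_0$ exceed the covering radius of $\Gamma o$. Let $x_N(p)$ be the point at distance $N$ from $p$ on the ray towards $x$. For $g\in\Gamma$ put
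\[
I_g=\{x\in\partial\Gamma:\dist(go,x_N(o))\le2r_0+1\}.
\]
Only finitely many of these sets are non-empty, and they cover $\partial\Gamma$. Choose smooth functions $p_g\ge0$ on $X$, positive on $\xi(I_g)$ and supported within $\epsilon_1$ of it, such that $\sum p_g\le1$ with equality near $\Lambda$. For a vertex $v$ put $M(y)v=\sum_gp_g(v^{-1}y)\,vg$.

The oriented chains $v_0\wedge\dots\wedge v_i$ of the full simplex on $\Gamma$ form a free resolution containing $C_*(Y)$. Let $\Phi$ be an equivariant chain retraction onto $C_*(Y)$. Define kernels
\begin{align*}
K[v_0,\dots,v_i]&=\Phi(Mv_0\wedge\dots\wedge Mv_i),\\
T[v_0,\dots,v_i]&=-\Phi\sum_l(-1)^l\,v_0\wedge\dots\wedge v_l\wedge Mv_l\wedge\dots\wedge Mv_i,
\end{align*}
where the second expression is to be antisymmetrised in the vertices. The usual prism identity gives
\begin{equation}\label{homotopy}
1-K=\partial T+T\partial .
\end{equation}
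This holds for the kernels at points of $\Lambda$, and for the operators modulo $\NN$. On vertices, $K_s$ is the transfer operator $\LL_sf=\sum_g(p_gf)\cdot g$.

\begin{lemma}\label{branches}
If $N$ is large and $\epsilon_1$ is then small, there are $\epsilon_0>0$ and $R_1\geq1$ with the following properties.
\begin{enumerate}
\item A branch $\gamma$ of $K$ at $y$ has $c(\gamma,y)\ge1$, and $\|D\gamma\|\le\frac12$ on the ball $B(y,\epsilon_0)$. This ball meets $\Lambda$.
\item For $y=\xi(x)$, the chains $K(y)^n\sigma$ and $T(y)K(y)^n\sigma$ lie within $R_1$ of the ray from $\sigma$ to $x$. Each application of $K(y)$ advances by at least $1$ towards $x$, as measured by the Busemann function.
\item $\LL_s^nf=\sum_{|\gamma|\ge n}(p^{(n)}_\gamma f)\cdot\gamma$ with $0\le p_\gamma^{(n)}\le1$. If $\gamma$ is a branch at $y$ here, then $y$ is within $\epsilon(R_1)$ of $\xi(O_{R_1}(\gamma))$.
\end{enumerate}
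\end{lemma}

\begin{proof}
Let $\gamma$ be a branch at $y$ coming from $\sigma_a=[v_0,\dots,v_i]$. Then $\gamma y\in\bigcap_lv_l\operatorname{supp}p_{g_l}$ for some $g_l$. For small $\epsilon_1$, compactness shows that $\gamma y$ is as close as we wish to some $\xi(x')$ with $x'\in\bigcap_lv_lI_{g_l}$. The points $v_lg_lo$, and hence $\gamma o$, are then within some $R$ of $x'_N(o)$, with $R$ independent of $N$. Thus $\gamma^{-1}x'\in O_R(\gamma)$ and $|\gamma|\ge N-R$. Lemma \ref{data}(4) gives (1).

For (2), put $x=\infty$ in the upper half-plane. Each step multiplies the height by $e^{N+O(1)}$, and moves horizontally by a bounded multiple of the new height. Summing a geometric series gives a bound $R_1$, which does not depend on $\epsilon_1$.

For (3), $p_\gamma^{(n)}$ is the coefficient of $\gamma$ in $M^n1$, so it lies in $[0,1]$. Let $\gamma=g_1\cdots g_n$ be a branch at $y$, and let $\xi(x)$ be a nearest point of $\Lambda$ to $y$. By (1), $\xi(g_i\cdots g_nx)$ stays close to $g_i\cdots g_ny$. So the path $g_1\cdots g_io$ makes steps towards $\gamma x$ of the kind just considered. Hence $x\in O_{R_1}(\gamma)$ and $|\gamma|\geq n$.
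\end{proof}

By (1), each branch at least halves the distance to $\Lambda$. So every element of $\NN$ is killed by a power of $K_s$. On the Sobolev space $\mathcal H^l$ the chain rule gives
\[
\|\nabla^lK_sf\|_{L^2}\le C2^{-l}\|\nabla^lf\|_{L^2}+C_l\|f\|_{\mathcal H^{l-1}},
\]
where $C$ is independent of $l$ and locally uniform in $s$. Thus the essential spectral radius is at most $C2^{-l}$ \cite{Hennion}. The eigenvalues outside this radius and their generalised eigenvectors do not change when $l$ increases, so the latter are smooth. For $\mathrm{Re}(s)$ large, $K_s$ contracts the supremum norm. By the analytic Fredholm theorem, $1-K_s$ is invertible on smooth chains for $s$ outside a discrete set.

\subsection{Traces}
There is $n_0$ such that, for $n\ge n_0$, each branch of $\partial_s'T_sK_s^n$ at $y$ is a $\frac12$-contraction on a ball of fixed radius about $y$, and halves the distance from $y$ to $\Lambda$. A fixed point of such a branch $\gamma$ must be $\xi(\gamma^+)$. The \emph{flat trace} of the term $f\mapsto(af)\cdot\gamma$ is
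\[
a(\xi(\gamma^+))\,e^{-s\ell(\gamma)}\tr U(\gamma^{-1})\,\frac{\tr\wedge^kD_\gamma}{\det(1-D_\gamma)}.
\]
We write $\Str^\flat$ for the sum of the flat traces of the diagonal components, with sign $(-1)^{\dim\sigma_a}$. We write $\Str$ for the same alternating sum of ordinary traces.

\begin{lemma}\label{trace}
For $\mathrm{Re}(s)$ large, $\mathcal D_k(s)-\sum_{n\ge n_0}\Str^\flat(\partial_s'T_sK_s^n)$ is a finite sum of exponentials.
\end{lemma}

\begin{proof}
Both series converge absolutely for $\mathrm{Re}(s)$ large. For $\sigma=g\sigma_a$ put $b(\sigma)(y)=c(g,g^{-1}y)$, and regard $b$ as a diagonal operator. Then $b(\gamma\sigma)(\gamma y)=b(\sigma)(y)+c(\gamma,y)$, and $\partial_s'$ has kernel $[\partial,b]=\partial b-b\partial$.

Fix $\gamma\neq1$ and evaluate all kernels at $\xi(\gamma^+)$, so that they commute with $\gamma_0$. Use the upper half-plane with $\gamma z=\lambda z$, where $\lambda>1$, and locate simplices by their barycentres. We may discard finitely many conjugacy classes, and so assume that $\lambda$ is large. For $m$ large in terms of $\lambda$, put $T_m=\sum_{n<m}TK^n$. Then $\partial T_m+T_m\partial=1-K^m$. The terms with $n<n_0$ or $n\ge m$ cannot carry $\sigma$ to $\gamma\sigma$. Collecting the conjugates of $\gamma$, we see that it suffices to prove
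\begin{equation}\label{local}
\sum_{\sigma\bmod\langle\gamma_0\rangle}(-1)^{\dim\sigma}\big([\partial,b]T_m\big)(\sigma,\gamma\sigma)=\ell(\gamma_0).
\end{equation}
By Lemma \ref{branches}(2), only simplices near the axis contribute, so the sum is finite.

If $b$ were $\gamma_0$-periodic, rearranging the left side would give
\[
-\sum(-1)^{\dim\sigma}b(\sigma)(1-K^m)(\sigma,\gamma\sigma)=0 .
\]
So we may replace $b$ by any function with $b(\gamma_0\sigma)=b(\sigma)+\ell(\gamma_0)$. Take a step function which jumps across the $\langle\gamma_0\rangle$-translates of $\{|z|=1\}$, and let $J$ be the indicator of $\{|z|<1\}$. The left side of \eqref{local} unfolds to $-\ell(\gamma_0)\Str(\gamma^{-1}[\partial,J]T_m)$, where $\Str$ now sums the diagonal entries over all of $Y$. Consider the chain map
\[
\Psi=1-\partial JT_m-JT_m\partial=(1-J)+JK^m-[\partial,J]T_m .
\]
The operators $\gamma^{-1}(1-J)$ and $\gamma^{-1}JK^m$ have zero diagonal. Thus \eqref{local} says that the Lefschetz number $\Str(\gamma^{-1}\Psi)$ equals $1$.

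Let $e$ send every vertex to one fixed vertex near $i$, and every other simplex to zero. Choose $B$ with $1-e=\partial B+B\partial$, such that $B\sigma$ lies within a uniform distance of the segment from $i$ to $\sigma$. Since $\Psi$ preserves the augmentation, $\Str(\gamma^{-1}\Psi e)=1$. The contributions of $\partial B$ and $B\partial$ cancel, provided that $(\gamma^{-1}\Psi B)(\sigma,\tau)\ne0$ for only finitely many pairs in which $\sigma$ is a face of $\tau$.

Take such a pair, located at $z$. Then $\gamma\tau$ occurs in $\Psi\sigma'$ for some $\sigma'$ near the segment $[i,z]$. So $\lambda z$ is near the vertical ray above a point of this segment, whose real part lies between $0$ and $\mathrm{Re}\,z$. This gives $(1-\lambda^{-1})|\mathrm{Re}\,z|\le C\,\mathrm{Im}\,z$. Hence $\sigma$ and $\sigma'$ are near the axis, with bounds independent of $\lambda$ and $m$. If $|z|$ is very large then $\Psi\sigma'=\sigma'$, so $\lambda|z|\le C|z|$. This is false for large $\lambda$. If $|z|$ is very small then $\Psi\sigma'=K^m\sigma'$, so $e^m|z|\le C\lambda|z|$. This is false for large $m$. Only finitely many pairs remain.
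\end{proof}

The next argument follows Liverani \cite{Liv}.

\begin{lemma}\label{flat}
Fix $s_0\in\C$. For $s$ near $s_0$, let $\Pi_s$ be the spectral projection of $K_s$ for a small disc about $1$, and put $Q_s=T_s(1-K_s)^{-1}$. Then $\mathcal D_k$ is meromorphic on $\C$, and $\mathcal D_k(s)-\Str(\partial_s'Q_s\Pi_s)$ is holomorphic at $s_0$.
\end{lemma}

\begin{proof}
Write $A=\partial_s'T_s$, and let $\Delta\geq0$ be the Hodge Laplacian of $X$. The operator $AK^n$ has exponentially many terms. Their coefficients and branches have exponentially bounded $C^2$ norms. The Gaussian expansion of the heat kernel at the fixed point of each contraction gives
\[
\Str^\flat(AK^n)=\Str(AK^ne^{-t\Delta})+O(C_0^nt^{1/2}),\qquad 0<t<1 .
\]
Enlarge $C_0$ so that it exceeds both $1$ and the norm of $K$ for the supremum norm.

Let $\Pi^\varrho$ be the spectral projection for $\{|z|>\varrho\}$ on $\mathcal H^l$. Here $l$ is large in terms of $\varrho$, and no eigenvalue has modulus $\varrho$. The trace norm of $e^{-t\Delta}$ on every $\mathcal H^l$ is $O(t^{-\dim X/2})$, and $\Pi^\varrho$ has smooth finite-dimensional range. Therefore
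\[
\Str^\flat(AK^n)=\Str(AK^n\Pi^\varrho)+O(C_0^nt^{1/2})+O(\varrho^nt^{-\dim X/2}).
\]
Take $t=(2C_0)^{-2n}$ and $\varrho$ small. The error is then $O(2^{-n})$, locally uniformly in $s$. So $\sum_{n\geq n_0}z^n\Str^\flat(AK^n)$ differs from $\Str(A(zK)^{n_0}(1-zK)^{-1}\Pi^\varrho)$ by a function holomorphic in $|z|<2$ and, locally, in $s$. Put $z=1$ and use Lemma \ref{trace}. Replacing $\Pi^\varrho$ by $\Pi_s$, and $K^{n_0}$ by $1$, changes the result by a function holomorphic at $s_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{order}]
Write $\Pi_s=\iota_s\pi_s$, where $\iota_s$ and $\pi_s$ are holomorphic and $\pi_s\iota_s$ is the identity of a fixed finite-dimensional graded space $E$. The map $\pi_s$ kills $\NN$. Let $q$ be the characteristic polynomial of $K_s$ on the range of $\Pi_s$. Then $q(K_s)$ is invertible on $\NN$ and on the smooth chains in $\ker\Pi_s$. So, on germs, $\Pi_s$ is the projection onto $\ker q(K_s)$ along $\operatorname{im}q(K_s)$. It therefore commutes with $\partial_s$.

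Thus $\pi$ is a chain map to $(E,\partial_E)$, where $\partial_E=\pi\partial\iota$. It induces an isomorphism on the homology of germs, because $1-K$ is invertible and null-homotopic on its kernel. For $s\ne s_0$ near $s_0$ we have $\partial Q+Q\partial=1$ on germs, so $Q_E=\pi Q\iota$ contracts $E$. Hence $E$ has Euler characteristic zero. This proves the assertions about dimensions, and it applies equally to invariant summands.

Differentiating $\pi\partial=\partial_E\pi$ gives
\begin{align*}
\Str(\partial'Q\Pi)&=\Str(\partial_E'Q_E)-\Str\big(\pi'(Q\partial+\partial Q)\iota\big)\\
&=\Str(\partial_E'Q_E)-\Str(\pi'\iota).
\end{align*}
The last term is holomorphic. The term $\Str(\partial_E'Q_E)$ does not depend on the choice of contraction, since two contractions differ by a commutator with $\partial_E$, and $\partial_E'$ anticommutes with $\partial_E$.

By the Smith normal form, we can choose $\iota$ and $\pi$ so that $E$ is a sum of complexes $\C\to\C$ given by multiplication by $(s-s_0)^e$. Such a summand in degrees $i+1$ and $i$ contributes $(-1)^ie/(s-s_0)$. So the pole is at most simple, with integer residue.

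Finally let $s_0=0$. The summands with $e\ge1$ number $\dim H^2$ for $i=0$, and $\dim H^0$ for $i=1$. The complex \eqref{bock} is exact at $H^0$ if and only if $e\le1$ for all summands with $i=1$. It is exact if and only if $e\le1$ for all summands. Since $\dim H^2-\dim H^0=\dim H^1-2\dim H^0$, the result follows.
\end{proof}

\section{The pole of the zeta function at zero}\label{sec:pole}

\begin{prop}\label{coh}
For the data of Lemma \ref{data} the following hold.
\begin{enumerate}
\item $H^*(\Gamma,\Omega^k\otimes U)=0$ for $k\ge2$. Also $H^0(\Gamma,\Omega^1\otimes U)=0$ and $H^0(\Gamma,\Omega^0\otimes U)=U^\Gamma$.
\item The sequence
\[
0\to H^1(\Gamma,U)\to H^1(\Gamma,\Omega^0\otimes U)\xrightarrow{\ \dd\ }H^1(\Gamma,\Omega^1\otimes U)\to0
\]
is exact.
\item The complex \eqref{bock} is exact for $k=0$ and $k=1$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
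By \eqref{alt} and Proposition \ref{order}, $\zeta(s,\ell,U^*)$ is meromorphic. By Proposition \ref{coh}, the order of its pole at zero is
\[
\operatorname{Res}_0\mathcal D_0-\operatorname{Res}_0\mathcal D_1=\dim H^1(\Gamma,U)-2\dim U^\Gamma=|\chi|\dim U.\qedhere
\]
\end{proof}

The rest of the section proves Proposition \ref{coh}. The cohomology of $\Gamma$ is the $\Gamma/\Gamma'$-invariant part of that of $\Gamma'$, and taking invariants is exact. So we may assume that $\Gamma=\Gamma'$. We put $s=0$ and $\LL=\LL_0$. We write $\delta=\max_j\delta_j$, where $\delta_j$ and the length measure $m_j$ belong to $\rho_j$. We take $N$ so large that every $c_j$ is positive on the branches of $\LL$.

\subsection{Forms of positive degree}
An invariant germ of positive degree vanishes near each $\xi(\gamma^+)$, as one sees by iterating $\gamma$. By minimality it vanishes near $\Lambda$. This gives the assertions about $H^0$. On forms of degree $k\ge2$, Lemmas \ref{contract}, \ref{shadow} and \ref{branches}(3) give
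\[
\|\LL^n\|_\infty\le C\sum_{|\gamma|\ge n}\delta(\gamma)^2\to0 .
\]
So $1-\LL$ is invertible, and $H^2\cong H_0=0$. The Euler characteristic is zero, so $H^1=0$ too. This proves part (1).

We have $\Omega^1=\bigoplus_j\Omega_j^1$, according to the factors of $X$. A $U$-valued form in the $j$th summand restricts along $\xi$ to a measure on $\partial\Gamma$ with density in $L^1(m_j,U)$. These restrictions are dense in $L^1$. We write $\int$ for integration along $\Lambda$.

On measures, $\LL$ is a contraction of $L^1$. For trivial $U$ it is the transition operator of the Markov chain which moves from $x$ to $g^{-1}x$ with probability $p_g(x):=p_g(\xi(x))$.

\begin{lemma}\label{L1}
On forms in the $j$th summand, the Ces\`aro means of $\LL^n$ converge to the spectral projection $\Pi$ at $1$. Restriction along $\Lambda$ is injective on the range of $\Pi$, and $\|\Pi\phi\|_{L^1}\le\|\phi\|_{L^1}$.
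\end{lemma}

\begin{proof}
Suppose first that $\phi$ restricts to zero, and let $\gamma$ be a branch of $\LL^n$ at $y$. Use the coordinates \eqref{svd} in the $j$th factor, and freeze the coefficients of $\phi$ at $u(\gamma)\in X$. By Lemma \ref{contract},
\[
\gamma^*\phi=\sum_ia_i\,\dd w_i+O(\delta(\gamma)^2)
\]
both at $y$ and on $\xi(O_1(\gamma))$, with constant $a_i$. Integrate along a quarter circle $I\subset O_1(\gamma)$. We find that some affine function $a_1+\sum_{i\geq2} a_iw_i$ is $O(\delta(\gamma)^2)$ on $\xi_j(I)$. Since $\xi_j(I)$ spans $V_j$, and there are only four choices of $I$, all the $a_i$ are $O(\delta(\gamma)^2)$. Hence
\[
\|\LL^n\phi\|_\infty\le C\sum_{|\gamma|\ge n}\delta(\gamma)^2\to0 .
\]

It follows that restriction is injective on the sum of the generalised eigenspaces for eigenvalues of modulus at least $1$. As $\LL$ contracts $L^1$, its powers are bounded on this finite-dimensional space. They decay exponentially on its spectral complement. The lemma follows.
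\end{proof}

By density, the Ces\`aro means of $\LL^nm_j$ converge in $L^1$ to the restriction of a smooth form. So there is a real form $\phi_j=\LL\phi_j$ which restricts to a stationary probability measure $\mu_j\ll m_j$. It defines a $1$-cycle
\[
z_j=\sum_gp_g\phi_j\otimes[1,g]
\]
on the full simplex, with coefficients in $\Omega_j^1$. Up to a universal sign, $\int c_k\cap z_j$ is the drift
\begin{equation}\label{drift}
d_{jk}=\sum_g\int p_g(x)\,c_k(g,\xi(g^{-1}x))\,\dd\mu_j(x)>0 .
\end{equation}

\begin{lemma}\label{oneforms}
Integration identifies $H_0(\Gamma,\Omega^1_j\otimes U)$ with $U^\Gamma$, and $H_1(\Gamma,\Omega^1_j\otimes U)=[z_j]\otimes U^\Gamma$. The class $[\dd c_j]$ is Poincar\'e dual to $\beta_j[z_j]$, where the real numbers $\beta_j$ are non-zero and all have the same sign. The numbers
\[
I_{jk}=\Big\langle\int\dd c_j\cup c_k,[S]\Big\rangle
\]
are also non-zero and of one sign. Finally, $\int z_j=0$ in $H_1(\Gamma,\R)$.
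\end{lemma}

\begin{proof}
A $\Gamma$-invariant linear functional on $\Omega_j^1\otimes U$ kills the range of $1-\LL$, so it factors through $\Pi$. By Lemma \ref{L1} it is bounded for the $L^1$ norm. It is therefore given by an equivariant element of $L^\infty(m_j,U^*)$, which is constant by Proposition \ref{ergodic}. This computes $H_0$. Since $H_2=0$, the space $H_1$ has the same dimension, and $[z_j]\ne0$ by \eqref{drift}. This computes $H_1$ and defines $\beta_j$.

Suppose that $\dd c_j(\gamma,\cdot)=\gamma^*\phi-\phi$ for all $\gamma$. Integrating along an arc from $\gamma^-$ to $\gamma^+$ gives $\ell_{\rho_j}(\gamma)+\ell_{\rho_j}(\gamma^{-1})=0$, which is false. So $\beta_j\ne0$. As $\int\dd c_j=0$, we get $\int z_j=0$ in homology.

We have $I_{jk}=\pm\beta_jd_{jk}$ with a universal sign. The identity $\int\dd(c_j\cup c_k)=0$ and graded commutativity give $I_{jk}=I_{kj}$. By \eqref{drift}, the $\beta_j$ have the same sign, and so do the $I_{jk}$.
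\end{proof}

Thus $\int c\cap z_j=\pm\sum_kt_kd_{jk}\ne0$. This proves part (3) for $k=1$.

\subsection{The Euler class}
We measure angles in full turns. Let $E$ be an oriented edge, from $vo$ to $wo$, of the tiling by copies of $P$. For $q\in\mathbb H^2\cup\partial\Gamma$ not on $E$, let $\theta_E(q)\in\R$ be the total change along $E$ of the angle from $E$ to the direction of $q$. The exterior angles of $P$ add up to $1-\chi$, so
\begin{equation}\label{GB}
\sum_{E\subset\partial P}\theta_E(q)=1_P(q)-\chi .
\end{equation}
Let $A(q)\in\R/\mathbb Z$ be the direction of $q$ from $o$. Modulo $1$, the function $\theta_E(q)$ is $A(w^{-1}q)-A(v^{-1}q)$ plus a constant.

Choose a smooth $\R/\mathbb Z$-valued function $\hat A$ near $\Lambda$ with $\hat A\circ\xi=A+k$ on $\partial\Gamma$, where $k$ is real and $|k|<\frac14$. The function
\begin{equation}\label{eE}
e_E(\xi(x))=\theta_E(x)+k(w^{-1}x)-k(v^{-1}x)
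\end{equation}
is a real lift of $\hat A\circ w^{-1}-\hat A\circ v^{-1}$ plus a constant. As such it extends to a germ $e_E\in\Omega^0$. We obtain an equivariant $1$-cochain $e$. Its differential $\dd e$ is the coboundary of the closed form $\vartheta_0=\dd\hat A$, which has period $1$. By \eqref{GB}, the coboundary of $e$ is the constant $2$-cocycle $-\chi$.

We can now prove part (2). The last map is onto by Lemma \ref{oneforms}. The first is injective because $H^0(\Gamma,\Omega^1\otimes U)=0$. Suppose that $a$ is a cocycle and that $\dd a$ is the coboundary of $\vartheta$. Then $\dd\vartheta$ is invariant, hence zero, and the period $n=\int\vartheta$ lies in $U^\Gamma$. Germs of forms compute the \v Cech cohomology of the circle $\Lambda$, so $\vartheta-n\vartheta_0$ is exact. After changing $a$ by a coboundary, $a-ne$ is thus a cochain with values in $U$. Taking its coboundary gives $\chi n=0$ in $H^2(\Gamma,U)\cong U^\Gamma$. So $n=0$, and $a$ comes from $H^1(\Gamma,U)$.

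\subsection{Positivity of the variance}

\begin{lemma}\label{chain}
Let $\Gamma$ act isometrically on a Euclidean space. Let $F$ be a measurable map to this space such that $F(g^{-1}x)=g^{-1}F(x)$ for $\mu_j$-almost every $x$ and all $g$ with $p_g(x)>0$. Then $F$ is $\mu_j$-almost everywhere equal to a fixed point of $\Gamma$.
\end{lemma}

\begin{proof}
For fixed $x$, call $vg$ a child of $v$ if $p_g(v^{-1}x)>0$. Suppose that $vo$ is within $r_0$ of the point at time $t$ on a ray to $x$. By convexity and the definition of $I_g$, its children include all vertices within $r_0$ of the points at times in $[t+N-1,t+N+1]$. So its descendants include all distant vertices within $r_0$ of the ray. Rays to $x$ are asymptotic, so any two vertices have a common descendant.

Up to a null set, the Markov chain preserves $D=\{\dd\mu_j/\dd m_j>0\}$. By ergodicity, for $m_j$-almost every $x$ there is $v$ with $v^{-1}x\in D$. The point $vF(v^{-1}x)$ is unchanged on passing to a child, so it is independent of $v$. This extends $F|_D$ to an equivariant map, and Proposition \ref{ergodic} applies.
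\end{proof}

The next lemma plays the part of the semisimplicity argument in \cite{DZ}. Its proof uses a martingale decomposition in the manner of Gordin \cite{Gordin}.

\begin{lemma}\label{variance}
If $h\in H^1(\Gamma,U)$ and $c\cup h=0$ in $H^2(\Gamma,\Omega^0\otimes U)$, then $h=0$.
\end{lemma}

\begin{proof}
Suppose that $h\ne0$. Let $\Gamma$ act on $\hat U=U\oplus\R$ by
\[
\gamma(y,t)=(U(\gamma)y+th(\gamma),t).
\]
On $\{t=1\}$ this is an affine isometric action $\gamma\star y$ with no fixed point. In this proof, tensor products with $\hat U$ are taken over $\R$ and with real forms.

The connecting map for $0\to U\to\hat U\to\R\to0$ is the cup product with $\pm h$. So $[c]$ lifts to $H^1(\Gamma,\Omega^0\otimes\hat U)$. Apply $\dd$ and Poincar\'e duality. We obtain classes $Z_j\in H_1(\Gamma,\Omega_j^1\otimes\hat U)$ which lift $t_j\beta_j[z_j]$. Exact forms have zero integral, so
\begin{equation}\label{sumzero}
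\sum_j\int Z_j=0\quad\text{in }H_1(\Gamma,\hat U).
\end{equation}
Define a linear functional $q$ on $H_1(\Gamma,\hat U)$ by
\[
q\big((y,1)\otimes[v,w]\big)=|y-h(w)|^2-|y-h(v)|^2 .
\]
This is well defined: the expression is affine in $y$, is $\Gamma$-invariant, and vanishes on boundaries. Two lifts of $[z_j]$ differ by a class from $[z_j]\otimes U^\Gamma$, whose integral is zero by Lemma \ref{oneforms}. So $q_j=q(\int Z)$ is the same for all lifts $Z$ of $[z_j]$. Now \eqref{sumzero} gives $\sum_jt_j\beta_jq_j=0$. The numbers $t_j\beta_j$ have one sign, so we reach a contradiction once we show that every $q_j>0$.

To construct a convenient lift, let $x_0$ have law $\mu_j$, choose $g$ with probability $p_g(x_0)$, and put $x_1=g^{-1}x_0$. Then $x_1$ also has law $\mu_j$. The form $\hat\phi=(\psi,\phi_j)$ is fixed by $\LL$ exactly when
\[
(1-\LL)\psi=f:=\sum_gh(g^{-1})\,g^*(p_g\phi_j).
\]
We claim that $\Pi f=0$. Along $\Lambda$ we have $|f|\le C\mu_j$, so $\Pi f$ restricts to $F_1\mu_j$ with $F_1$ bounded. Invariance under $\LL$ says that
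\[
\mathbb E\big[U(g)^{-1}F_1(x_0)\mid x_1\big]=F_1(x_1).
\]
The variables $U(g)^{-1}F_1(x_0)$ and $F_1(x_1)$ have the same $L^2$ norm, so they are equal. By Lemma \ref{chain}, $F_1$ is a constant in $U^\Gamma$. It is the $U^\Gamma$-component of $\int f$. This is the value on $-\int z_j$ of the $U^\Gamma$-component of $h$, and so it vanishes. Lemma \ref{L1} now proves the claim.

Hence $\psi=\lim_{t\uparrow1}\sum_nt^n\LL^nf$ exists, is smooth, and solves the equation. It restricts to $F\mu_j$ with $F\in L^1(\mu_j)$. Put $G=g^{-1}\star F(x_0)$. The invariance of $\hat\phi$ says that $\mathbb E[G\mid x_1]=F(x_1)$. For the lift $Z=\sum_gp_g\hat\phi\otimes[1,g]$ we find
\[
q_j=\mathbb E\big[|F(x_0)-h(g)|^2-|F(x_0)|^2\big]=\mathbb E\big[|G|^2-|F(x_0)|^2\big].
\]
Let $\omega_R(y)$ be the convex function equal to $|y|^2$ for $|y|\le R$, and to $2R|y|-R^2$ otherwise. Since $|G|-|F(x_0)|$ is bounded, dominated convergence and stationarity give
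\begin{align*}
q_j&=\lim_{R\to\infty}\mathbb E\big[\omega_R(G)-\omega_R(F(x_1))\big]\\
&=\lim_{R\to\infty}\mathbb E\big[\omega_R(G)-\omega_R(F(x_1))-D\omega_R(F(x_1))(G-F(x_1))\big].
\end{align*}
The last integrand is non-negative and tends to $|G-F(x_1)|^2$. By Fatou's lemma, $q_j\ge\mathbb E|G-F(x_1)|^2$. If this expectation were zero, Lemma \ref{chain} would give a fixed point for the affine action. So $q_j>0$.
\end{proof}

It remains to prove part (3) for $k=0$. Exactness at $H^0$ holds because $[\dd c]\ne0$. By part (2) and Lemma \ref{oneforms}, a class in $H^1$ has the form
\[
a=h+\sum_kt_kc_k\otimes y_k,\qquad h\in H^1(\Gamma,U),\quad y_k\in U^\Gamma .
\]
Suppose that $c\cup a=0$. Apply $\dd$, take the $j$th summand and integrate. Since $\int\dd c_j=0$, we obtain
\[
\sum_kt_jt_kI_{jk}(y_k-y_j)=0\qquad(1\le j\le r).
\]
The coefficients all have one sign. Taking $j$ to maximise any real coordinate of $y_j$, we see that the $y_k$ have a common value $y$. Then $a-c\otimes y$ lies in $H^1(\Gamma,U)$, and its product with $c$ is zero because $c\cup c=0$. By Lemma \ref{variance}, $a=c\otimes y$. So \eqref{bock} is exact at $H^1$. Its Euler characteristic is zero, so it is also exact at $H^2$. This completes the proof of Proposition \ref{coh}.

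\section{The Poincar\'e series at zero}\label{sec:poincare}

\begin{prop}\label{etasimple}
Let $\rho_1,\dots,\rho_r$ be simple representations of $\Gamma$. Let $n_j(\gamma)$ be the logarithm of the operator norm of $\rho_j(\gamma)$ between two fixed Euclidean norms on $V_j$. Let $n=\sum t_jn_j$ with $t_j>0$. Then $\sum_\gamma e^{-sn(\gamma)}$ is meromorphic in a half-plane $\mathrm{Re}(s)>-\epsilon$. It is holomorphic at $0$, with value $1/\chi$.
\end{prop}

\begin{proof}
Define $c_j$ using the target norm, and put $c=\sum t_jc_j$ on $X=\prod\mathbb P(V_j)$. Define $u(\gamma)\in X$ using the singular value decompositions for the given norms, with arbitrary choices for the finitely many $\gamma$ where it is not determined. The matrix $e^{-2n_j(\gamma)}\rho_j(\gamma)\rho_j(\gamma)^*$ is within $O(\delta(\gamma)^2)$ of the orthogonal projection onto $u_j(\gamma)$. Perturbation of a simple eigenvalue gives, for fixed $g$,
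\begin{equation}\label{almost}
\begin{aligned}
\dist(u(g\gamma),gu(\gamma))&=O(\delta(\gamma)^2),\\
n_j(g\gamma)-n_j(\gamma)-c_j(g,u(\gamma))&=O(\delta(\gamma)^2).
\end{aligned}
\end{equation}

For $f\in C^\infty(X)$ put $\nu_s(f)=\sum_\gamma e^{-sn(\gamma)}f(u(\gamma))$. This is a finite sum when $f\in\NN$. Given a chain $z=\sum_gf_g\otimes[1,g]$ with smooth coefficients, let $z^u$ be the chain with coefficients $f_g\circ u$ in the module $\mathcal F$ of all functions on $\Gamma$. Thus
\[
\partial z^u(\gamma)=\sum_g\big(f_g(u(g\gamma))-f_g(u(\gamma))\big).
\]
Compare the term $\gamma$ in $\nu_s(f_g\cdot g)$ with the term $g\gamma$ in $\nu_s(f_g)$. By \eqref{almost} and Lemma \ref{shadow}, $\nu_s(\partial_sz)$ extends holomorphically to $\mathrm{Re}(s)>-\epsilon$, with bounds in terms of the $C^1$ norms of the $f_g$. Moreover
\begin{equation}\label{anomaly}
\nu_s(\partial_sz)\big|_{s=0}=\sum_\gamma\big[(\partial_0z)(u(\gamma))-\partial z^u(\gamma)\big].
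\end{equation}
Now $(1-\LL_s)f=(1-\sum p_g)f-\partial_s\sum_gp_gf\otimes[1,g]$. So $\nu_s\circ(1-\LL_s)$ is holomorphic in this half-plane, and $\nu_s$ is a meromorphic family of distributions there.

We next show that $\nu_s$ has no pole at zero. By \eqref{almost}, composition with $u$ is an equivariant map $\Omega^0\to\mathcal F/\ell^1(\Gamma)$. The space $H^1(\Gamma,\Omega^0)$ is spanned by the $c_j$ and by homomorphisms $h$. Their images are the coboundaries of the functions $n_j$ and $h$. So the map is zero on $H^1$, and by duality it is zero on $H_1$.

Suppose that $\partial_0z\in\NN$. Then $z^u$ is a boundary plus a chain with $\ell^1$ coefficients, and so $\sum_\gamma\partial z^u(\gamma)=0$. By \eqref{anomaly},
\[
\nu_s(\partial_sz-\partial_0z)\to0\quad\text{as }s\to0 .
\]
Suppose that $\nu_s$ has a pole at zero with leading coefficient $\nu$. It follows that $\nu(\partial_0'z)=0$ for every such $z$. Also $\nu$ vanishes on $\NN$ and on the range of $\partial_0$. These three spaces span $C^\infty(X)$, because \eqref{bock} is exact at $H^2$. Hence $\nu=0$, which is a contradiction.

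Finally we compute the value. The sides of $\partial P$ come in pairs, consisting of an edge $E_i$ and the reverse of $g_i^{-1}E_i$. Extend the germs $e_{E_i}$ smoothly to $X$ and put $z=\sum_ie_{E_i}\otimes[1,g_i]$. By \eqref{GB}, $\partial_0z-\chi\in\NN$. So \eqref{anomaly} gives
\begin{equation}\label{value}
\chi\,\nu_0(1)=\sum_\gamma\big[\chi-\partial z^u(\gamma)\big].
\end{equation}
Fix $p$ in the interior of $P$. Extend the function $k$ in \eqref{eE} continuously to $\Gamma\cup\partial\Gamma$, so that $k(\gamma)\equiv\hat A(u(\gamma))-A(\gamma p)$ modulo $1$ for large $|\gamma|$. Put
\[
\tilde e_E(\gamma)=\theta_E(\gamma p)+k(w^{-1}\gamma)-k(v^{-1}\gamma).
\]
The difference $\tilde e_E(\gamma)-e_E(u(\gamma))$ tends to zero. By \eqref{almost} it is $O(\delta(\gamma)^2)$ modulo $1$. It is therefore summable, and we may replace $z^u$ in \eqref{value} by $\tilde z=\sum_i\tilde e_{E_i}\otimes[1,g_i]$. The terms in $k$ cancel around $\partial P$, so \eqref{GB} gives $\chi-\partial\tilde z(\gamma)=1_P(\gamma p)$. Only $\gamma=1$ contributes, and $\chi\,\nu_0(1)=1$.
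\end{proof}

\begin{proof}[Proof of Theorem \ref{poincare}]
In the Zariski dense case, the representations $\tau_\alpha\circ\rho$ are simple, by Example \ref{ex:positive} and the proof of Lemma \ref{reduce}. So Proposition \ref{etasimple} applies. This includes the Hitchin case with $d=2$.

Let $\rho$ be Hitchin with $d\ge3$. Its Zariski closure has semisimple identity component, so there is an invariant splitting $\wedge^j\R^d=V_j\oplus V_j'$, where $V_j$ is the span of the limit curve. The restriction $\rho_j$ to $V_j$ is the core, and it is unimodular.

The space $V_j$ contains the tangent planes of the limit curve. Use a norm for which the splitting is orthogonal. By Example \ref{ex:hitchin}, for $|\gamma|$ large the two largest singular values $\sigma_1,\sigma_2$ of $\wedge^j\rho(\gamma)$ both come from $V_j$. The ratio $\sigma_3/\sigma_2$ decays exponentially, so $\wedge^2(\wedge^j\rho)$ is projective Anosov. Its core, without normalisation of the determinant, shows that $\rho_j$ is simple.

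The block of $\wedge^j\rho(\gamma)$ on $V_j'$ has norm $O(\sigma_3)$. Hence, for a suitable pair of Euclidean norms on $V_j$ and some $a'>0$,
\[
\log\|\wedge^j(a\rho(\gamma)b)\|=n_j(\gamma)+O\big(e^{-a'|\gamma|}\delta_j(\gamma)\big).
\]
By Lemma \ref{shadow}, $\eta(s)$ differs from the series in Proposition \ref{etasimple} by a function which is holomorphic in a half-plane $\mathrm{Re}(s)>-\epsilon$ and vanishes at $0$.
\end{proof}

Theorem \ref{intro} follows from Theorems \ref{main} and \ref{poincare}.

\section{Weights of mixed sign}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\rho_1,\rho_2$ be the holonomies of two hyperbolic structures on the oriented surface $S$. Let $*_j$ and $\|\cdot\|_j$ be their Hodge stars and Hodge norms on $H^1(S,\R)$. Let $t$ be the minimum of $\|h\|_1^2/\|h\|_2^2$. A minimiser $h$ satisfies $*_1h=t*_2h$.

Fix $\rho_1$. Obtain $\rho_2$ by pinching a non-separating curve to length $\epsilon$, keeping the other Fenchel--Nielsen coordinates fixed. Its collar has modulus comparable to $1/\epsilon$. Testing on a class with non-zero period around the curve gives $t=O(\epsilon)$. On the other hand, fixed generators of $\Gamma$ are represented by loops of length $O(\log(1/\epsilon))$. Hence $\log\|\rho_2\|\le L\log\|\rho_1\|+C_\epsilon$ with $L=O(\log(1/\epsilon))$. Choose $\epsilon$ so that $tL\le\frac12$.

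The cocycle $c=c_1-tc_2$ on $\R P^1\times\R P^1$ then satisfies Lemma \ref{data}, apart from the signs of the coefficients. So Proposition \ref{order} applies. Parts (1) and (2) of Proposition \ref{coh} do not involve $c$, and they still hold. The complex \eqref{bock} is exact for $k=1$, since $c\geq1$ on the branches of $\LL$ and so its drifts are positive. For $k=0$ it is exact at $H^0$. It therefore suffices to show that it is not exact at $H^1$. Since $h$ is not a multiple of $[c]$, we need only show that $c\cup h=0$.

Let $B=\dd\Omega^0$, and let $Z$ be the space of closed germs of $1$-forms. The cochain $e$ shows that $H^2(\Gamma,\C)$ maps to zero in $H^2(\Gamma,\Omega^0)$. So $\dd:H^2(\Gamma,\Omega^0)\to H^2(\Gamma,B)$ is injective. Let $\mathfrak d:H^1(\Gamma,\C)\to H^2(\Gamma,B)$ be the connecting map of $0\to B\to Z\to\C\to0$.

We compute $\dd c_j\cup h$ using equivariant forms on the hyperbolic plane of $\rho_j$. Let $\mathsf P(z,x)=-\mathrm{Im}\,(z-x)^{-1}$ be the Poisson kernel. Up to a universal constant, $c_j$ is represented by $\dd_z\log\mathsf P$. We have $\partial_x\log\mathsf P=2\,\mathrm{Re}\,(z-x)^{-1}$. By the Cauchy--Riemann equations, $\dd c_j$ is represented by a universal multiple of $*\dd_z(\mathsf P\,\dd x)$. Taking $h$ harmonic, we obtain
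\[
*\dd_z(\mathsf P\,\dd x)\wedge h=-\dd_z\big((\mathsf P\,\dd x)\,{*h}\big).
\]
The integral $\int\mathsf P\,\dd x$ is constant. Hence $\dd c_j\cup h=C\,\mathfrak d(*_jh)$ in $H^2(\Gamma,B)$, with $C$ independent of $j$. It follows that $\dd(c\cup h)=C\,\mathfrak d(*_1h-t*_2h)=0$, and so $c\cup h=0$.
\end{proof}

\end{document}
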